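\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dm}{\,d\mathfrak{m}}
\newcommand{\vel}{\mathsf{v}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Threshold dynamics for the Hartree equation]
{Threshold dynamics for the focusing, energy-critical Hartree equation without symmetry or finite mass}
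\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miao, Wu and Xu classified the radial solutions of the focusing energy-critical Hartree equation whose energy equals that of the ground state $W$, assuming finite mass when the kinetic energy exceeds that of $W$. We remove both assumptions, in all dimensions $d\ge5$. Every $\dot H^1$ solution with this energy scatters in both time directions, blows up in finite time in both directions, or is one of $W$, $W^\pm$ up to symmetries. We also prove finite time blowup for all data with smaller energy and larger kinetic energy than $W$. The main tool is a virial identity whose weight is built from the solution by means of the Monge--Amp\`ere equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of solutions to
\begin{equation}\label{har}
i\partial_tu+\Delta u+\big(|x|^{-4}*|u|^2\big)u=0,\qquad (t,x)\in\R\times\R^d,\quad d\ge5 .
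\end{equation}
Each $u_0\in\dot H^1(\R^d)$ generates a solution on a maximal interval $I=(-T_-,T_+)$, with conserved energy
\[
E(u)=\tfrac12N(u)-\tfrac14P(u),\qquad N(u)=\|\nabla u\|_2^2,\qquad
P(u)=\iint\frac{|u(x)|^2|u(y)|^2}{|x-y|^4}\,dxdy .
\]
By the symmetries of the equation we mean the scaling $u\mapsto\lambda^{\frac{d-2}2}u(\lambda^2t,\lambda x)$, translations in space and time, phase rotations, and the time reversal $u\mapsto\overline{u}(-t)$. The function $W=c_d(1+|x|^2)^{-\frac{d-2}2}$ is a static solution for a suitable $c_d>0$. Its images under the symmetries are called ground states.

Li, Miao and Zhang, following the radial result \cite{MXZ09} and the strategy of Kenig and Merle \cite{KM}, proved that $W$ is the threshold for scattering.

\begin{theorem}[\cite{LMZ}]\label{T:LMZ}
If a maximal solution of \eqref{har} satisfies $\sup_I\|\nabla u(t)\|_2<\|\nabla W\|_2$, then $I=\R$ and $u$ scatters in both time directions.
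\end{theorem}

If $E(u_0)<E(W)$ and $\|\nabla u_0\|_2>\|\nabla W\|_2$, finite time blowup is known for radial data in $L^2$ and for data of finite variance \cite{LMZ,MXZ09}. The level $E(W)$ was studied by Miao, Wu and Xu \cite{MWX}. The nondegeneracy of $W$ on which their argument rests was established by Li, Liu, Tang and Xu \cite{LLTX1,LLTX2}.

\begin{theorem}[\cite{MWX,LLTX2}]\label{T:MWX}
There are radial solutions $W^\pm$ of energy $E(W)$ which converge to $W$ in $\dot H^1$ as $t\to+\infty$ and satisfy $\|\nabla W^-\|_2<\|\nabla W\|_2<\|\nabla W^+\|_2$. The solution $W^-$ is global and scatters as $t\to-\infty$, while $T_-(W^+)<\infty$.
\end{theorem}

The main theorem of \cite{MWX} classifies the solutions of energy $E(W)$ with \emph{radial} data, under the further hypothesis $u_0\in L^2$ when $\|\nabla u_0\|_2>\|\nabla W\|_2$. We show that the classification holds in the whole energy space.

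\begin{theorem}\label{T:main}
Let $d\ge5$, let $u_0\in\dot H^1(\R^d)$ satisfy $E(u_0)=E(W)$, and let $u$ be the solution with data $u_0$ and maximal interval $I$.
\begin{enumerate}
\item[\rm(a)] If $\|\nabla u_0\|_2<\|\nabla W\|_2$, then $I=\R$, and either $u$ scatters in both time directions or $u=W^-$ up to symmetries.
\item[\rm(b)] If $\|\nabla u_0\|_2=\|\nabla W\|_2$, then $u=W$ up to symmetries.
\item[\rm(c)] If $\|\nabla u_0\|_2>\|\nabla W\|_2$, then either $I$ is bounded or $u=W^+$ up to symmetries.
\end{enumerate}
\end{theorem}

The proof of (c) also applies below the threshold.

\begin{theorem}\label{T:below}
If $u_0\in\dot H^1(\R^d)$, $E(u_0)<E(W)$ and $\|\nabla u_0\|_2>\|\nabla W\|_2$, then $I$ is bounded.
\end{theorem}

Its central step is a bound which is valid at every energy.

\begin{theorem}\label{T:nogrow}
There is a constant $C_d$ such that every nonzero $\dot H^1$ solution of \eqref{har} with $T_+=\infty$ satisfies
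$\liminf_{t\to+\infty}\|\nabla u(t)\|_2^2\le C_dE(u)$.
\end{theorem}

Let us compare these statements with what is known for the energy-critical NLS. The radial threshold classification is due to Duyckaerts and Merle \cite{DM} and to Li and Zhang \cite{LZ}. The analogue of (a) without symmetry is proved in \cite{SZ,MMMZ,CW}. Duyckaerts and Merle conjectured that the $L^2$ hypothesis in (c) is superfluous. Ma, Miao, Yang, Zhang and Zheng \cite{MMYZZ} recently confirmed this for radial data, and they treat nonradial data under a finite variance assumption or under an explicit upper bound on the kinetic energy. The classical blowup arguments \cite{Gl,OT} need finite variance or symmetry. For general $H^1$ data, finite time blowup was recently obtained by B.~Yang \cite{Ya} for the 3D cubic NLS, and in \cite{MC,SC} for critical regularity $0\le s_c\le\frac12$. Here $s_c=1$, and the mass may be infinite.

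The virial identity for a vector field $b$ has a favorable sign when $\nabla b\le I$ everywhere and $\nabla b$ is close to $I$, in enough directions, wherever $u$ concentrates. The mass flux controls the sums $\sum r_i^2$ and $\sum r_i^3$ for a family of balls that covers the concentration set over $[0,T]$. From these two bounds we construct fields for which $I-\nabla b$ has trace essentially at most $1$, respectively $2$, on that set. The first field suffices if the kinetic energy does not tend to infinity. The second is borderline, since it reproduces exactly the conserved energy. A small time-dependent correction, given by a planar variational problem, yields a strict gain and proves Theorem \ref{T:nogrow}. These fields are only Lipschitz, so each frequency of $u$ is paired with a suitable average of $b$.

Several ideas come from elsewhere. Weights that depend on marginals of the mass density appear in \cite{Ya,SC}. The covering argument is in the spirit of \cite{CKN}. The principle that a small set carries a divergence-free stress in only a few directions is suggested by \cite{ACP,ADHR}, and Serre \cite{Se} tested such stresses against Brenier maps. The analysis near $W$ follows \cite{DM,MWX}.

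Section \ref{S:pre} lists the known results that we use. Section \ref{S:vir} contains the virial identity and Section \ref{S:wei} the weights. Theorem \ref{T:nogrow} is proved in Section \ref{S:grow}. Section \ref{S:mod} studies solutions near the ground states. Sections \ref{S:sup} and \ref{S:sub} treat kinetic energy above and below that of $W$, and Section \ref{S:cla} completes the classification.

\section{Preliminaries}\label{S:pre}

Implicit constants depend only on $d$. We write $AB$ for the concentric dilate of a ball $B$, and $M$ for the centered maximal operator. Matrices carry the Hilbert--Schmidt norm. Orthogonality of functions refers to the real inner product of $\dot H^1$. We put
\[
N_W=N(W),\qquad \delta(u)=|N(u)-N_W|,\qquad V_u=|x|^{-4}*|u|^2,\qquad E'(u)=-\Delta u-V_uu .
\]

\subsection{The Cauchy problem}
On compact intervals $J\subset I$, solutions lie in $C(J;\dot H^1)$ and in
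\[
l(J)=L^6_tL_x^{\frac{6d}{3d-8}}\cap L^3_t\dot W_x^{1,\frac{6d}{3d-4}} .
\]
They are unique in this class, depend continuously on the data, and preserve $H^\infty$ regularity. By the stability theory, the set of data whose solutions scatter forward is open in $\dot H^1$. See \cite{MXZ08,MXZ09,LMZ}.

Let $\mathbf p=\Im(\bar u\nabla u)$, and let $\vel=|\mathbf p|/|u|\le|\nabla u|$, with $\vel=0$ where $u=0$. Then
\begin{equation}\label{flux}
\partial_t|u|^2=-2\dv\mathbf p,\qquad \Big|\frac d{dt}\|\zeta u\|_2\Big|\le2\|\vel\nabla\zeta\|_2
\end{equation}
for real Lipschitz $\zeta$ with $|\zeta|\lesssim_\zeta\langle x\rangle^{-1}$.

\subsection{Properties of the ground state}
The sharp inequality \cite[Section 2.2]{MWX} reads
\begin{equation}\label{sharp}
P(u)\le N(u)^2/N_W,\qquad P(W)=N_W=4E(W),
\end{equation}
with equality only for multiples of ground states. Suppose that $E(u)\le E(W)$. Then $N(u)=N_W$ only for ground states, so the sign of $N(u)-N_W$ is preserved by the flow. Moreover $P\ge2N-N_W$, whence $N(|u|)^2\ge N_WP\ge N^2-\delta^2$. As $\|\vel\|_2^2=N(u)-N(|u|)$, we get
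\begin{equation}\label{vdelta}
\|\vel\|_2\sqrt{N(u)}\le\delta(u)\qquad\text{if }E(u)\le E(W).
\end{equation}

Let $(u_n)$ be bounded in $\dot H^1$. G\'erard's profile decomposition \cite{Ge} gives, along a subsequence, weak limits $U^j$ of rescaled translates of $u_n$ such that
\begin{equation}\label{prof}
\sum_jN(U^j)\le N_*:=\lim N(u_n),\qquad \sum_jP(U^j)=P_*:=\lim P(u_n).
\end{equation}
By \eqref{sharp}, if $N_*>0$, the profile $U$ of largest kinetic energy satisfies
\begin{equation}\label{big}
N(U)\ge N_WP_*/N_*,\qquad 0\le P_*-P(U)\le(N_*-N(U))^2/N_W .
\end{equation}

\subsection{The linearized operator}
Let $\Phi(h)=\frac12E''(W)(h,h)$ and
\[
\mathcal N=\operatorname{span}_\R\{iW,\widetilde W,\partial_1W,\dots,\partial_dW\},\qquad \widetilde W=\tfrac{d-2}2W+x\cdot\nabla W .
\]
The kernel of $E''(W)$ in $\dot H^1$ is $\mathcal N$. For real $h$ this is \cite[Proposition 1.4]{LLTX2}, and for imaginary $h$ it follows from $W>0$.

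\begin{lemma}\label{L:coer}
If $h\perp\mathcal N$ and $h\perp W$, then $\Phi(h)\gtrsim\|h\|_{\dot H^1}^2$.
\end{lemma}

\begin{proof}
By \eqref{sharp}, $\Phi\ge0$ on $W^\perp$. Since $E''(W)W=2\Delta W$, the space $W^\perp$ is also $\Phi$-orthogonal to $W$. Hence any $h\perp W$ with $\Phi(h)=0$ lies in $\mathcal N$. The claim follows because $\Phi-\frac12N$ is weakly continuous.
\end{proof}

We shall use the uniqueness of $W^\pm$ in the radial class.

\begin{proposition}[{\cite[Section 7]{MWX}, \cite{LLTX2}}]\label{P:rad}
A radial solution with $\|u(t)-W\|_{\dot H^1}\le Ce^{-ct}$ for some $c>0$ and all large $t$ is $W$ or a time translate of $W^+$ or $W^-$.
\end{proposition}

\subsection{Coverings and square functions}
A ball $B$ of radius $r$ is called \emph{$\eta$-heavy} for $f$ if $\int_B|f|^2\ge\eta r^2$. We always have $r^{-2}\int_B|f|^2\lesssim N(f)$. By density of $C_c^\infty$, this gives the following fact.
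\begin{enumerate}
\item[(H)] If $f$ stays within distance $c\sqrt\eta$ of a compact subset of $\dot H^1$, its $\eta$-heavy balls lie in a fixed bounded set and have radii bounded from below.
\end{enumerate}

Consider a family of balls with the two properties in (H), and let $A\ge1$. Vitali's lemma selects finitely many members $B_i$ such that the $AB_i$ are disjoint and each member lies in some $5AB_i$. The \emph{tent function} of the family is the $1$-Lipschitz function
\[
\Lambda(x)=\sup\,(r-|x-y|)_+ ,
\]
the supremum being taken over the members $B(y,r)$. A \emph{Whitney partition} for $\Lambda$ with parameter $\tau\in(0,1]$ is a smooth partition of unity $(\chi_Q)$ of $\{\Lambda>0\}$, subordinate to balls $Q=B(x_Q,R_Q)$ with $R_Q=\tau\Lambda(x_Q)/100$. It can be chosen so that $|\nabla^j\chi_Q|\lesssim R_Q^{-j}$ and the balls $10Q$ have bounded overlap, uniformly in $\tau$.

Fix real radial functions $\psi,\omega\in C_c^\infty(B(0,1))$ with $\omega\ge0$, $\int\omega=1$, $\int\psi=0$ and $\int_0^\infty\hat\psi(r\xi)^2\,dr/r=1$. Write $\psi_r=r^{-d}\psi(\cdot/r)$, similarly $\omega_r$, and
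\[
f_r=\psi_r*f,\qquad d\mathfrak m=dx\,\frac{dr}r .
\]
Then $\iint|\nabla f_r|^2\dm=N(f)$ and $\iint r^{-2}|f_r|^2\dm\lesssim N(f)$. The next lemma goes back to \cite{CWW}.

\begin{lemma}\label{L:LP}
Let $\Theta(y,r)\ge0$ and $\Theta^*(x)=\sup_{|x-y|<r}\Theta(y,r)$. Then $\iint\Theta|f_r|^2\dm\le\int\Theta^*|f|^2$.
\end{lemma}

\begin{proof}
If $\Theta(y,r)>\lambda$, then $f_r(y)=(f\mathbf 1_{\{\Theta^*>\lambda\}})_r(y)$. Apply Plancherel's theorem and integrate in $\lambda$.
\end{proof}

\section{Monotonicity formula}\label{S:vir}

\subsection{The virial identity}
Let $K\ge1$. For a vector field $b$ put $b^r=\omega_{Kr}*b$ and
\[
\A_b(u)=\Im\iint\bar u_r\,b^r\cdot\nabla u_r\dm .
\]
By Lemma \ref{L:LP}, the underlying sesquilinear form satisfies, uniformly in $K$,
\begin{equation}\label{Abound}
\Big|\iint\bar f_r\,b^r\cdot\nabla g_r\dm\Big|\lesssim\big\|(M|b|^2)^{1/2}f\big\|_2\|\nabla g\|_2 .
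\end{equation}
Now let $b$ be $C^1$ with bounded gradient, and define
\[
X_bf=b\cdot\nabla f+\tfrac12(\dv b)f,\qquad A_bf=\int_0^\infty(X_{b^r}f_r)_r\,\frac{dr}r .
\]
If $b$ is affine, then $A_b=X_b$. Indeed $b^r=b$, and the symbol of $A_b-X_b$ is a directional derivative of the constant function $\int\hat\psi(r\xi)^2dr/r$. Consequently
\[
A_bf=X_bf+\mathcal R_bf,\qquad \mathcal R_bf(x):=(A_{b-L_x}f)(x),
\]
where $L_x$ is the affine map tangent to $b$ at $x$. Let $\osc(f;x,r)$ be the $L^1$ mean oscillation of $f$ on $B(x,r)$. On $B(x,r)$ we have $|f_r|+r|\nabla f_r|\lesssim\osc(f;x,2r)$, and so
\begin{equation}\label{Rbound}
|\mathcal R_bf(x)|\lesssim K\int_0^\infty\sup_{B(x,2Kr)}|\nabla b-\nabla b(x)|\;\osc(f;x,2r)\,\frac{dr}r .
\end{equation}
By Poincar\'e's inequality this is $\lesssim K\|\nabla b\|_\infty|x|^{1-d}*|\nabla f|$. Thus $\mathcal R_b$ maps $\dot H^1$ into $L^{\frac{2d}{d-2}}$.

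With $z=x-y$, we set
\begin{gather*}
F_b(u)=N(u)-\mathcal S_b(u)+\mathcal B_b(u)-\iint\frac{(b(x)-b(y))\cdot z}{|z|^6}|u(x)|^2|u(y)|^2-\Re\int V_u\bar u\,\mathcal R_bu,\\
\mathcal S_b(u)=\Re\iint(I-\nabla b^r)\nabla u_r\cdot\nabla\bar u_r\dm,\qquad
\mathcal B_b(u)=\frac12\Re\iint u_r\nabla\dv b^r\cdot\nabla\bar u_r\dm .
\end{gather*}
Since $|\nabla^2b^r|\lesssim\|\nabla b\|_\infty/(Kr)$,
\begin{equation}\label{Bbound}
|\mathcal B_b(u)|\lesssim K^{-1}\|\nabla b\|_\infty N(u).
\end{equation}
Hence $F_b$ is the sum of a quadratic and a quartic form on $\dot H^1$, both of norm $\lesssim K\|\nabla b\|_\infty$. It is covariant under scaling and translation. For $b=Hx+\mathrm{const}$ with $H$ symmetric, it reduces to
\[
F_H(u)=\int H\nabla u\cdot\nabla\bar u-\iint\frac{Hz\cdot z}{|z|^6}|u(x)|^2|u(y)|^2 .
\]

\begin{lemma}\label{L:vir}
Let $b\in C^1_c$. For $u\in H^\infty$ we have $F_b(u)=\Re\int E'(u)\overline{A_bu}$. Every solution of \eqref{har} satisfies $\frac d{dt}\A_b(u)=2F_b(u)$.
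\end{lemma}

\begin{proof}
After an integration by parts, the term $-\Delta u$ of $E'(u)$ contributes $N-\mathcal S_b+\mathcal B_b$. For the nonlinear term, write $A_b=X_b+\mathcal R_b$ and use
\[
-\Re\int V_u\bar uX_bu=\frac12\int|u|^2\,b\cdot\nabla V_u ,
\]
which becomes the double integral after symmetrization. As $X_{b^r}$ is skew-adjoint and $\partial_tu=-iE'(u)$, the second identity follows for $H^\infty$ solutions. Its integrated form extends to all solutions by continuous dependence.
\end{proof}

\subsection{Adapted weights}
Let $\D_k$ be the convex set of symmetric matrices with $0\le D\le I$ and $\tr D\le k$. Given $u$ and $\eta$, let $\varrho(x)$ be the largest radius of an $\eta$-heavy ball centered at $x$, or $0$ if there is none.

\begin{definition}\label{D:ad}
A $C^1$ field $b$ is \emph{$(k,\eps,\eta)$-adapted} to $u$ if $\dist(I-\nabla b,\D_d)\le\eps$ everywhere, and if at each point with $\varrho(x)>0$,
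\[
\dist(I-\nabla b(x),\D_k)\le\eps,\qquad |\nabla b(y)-\nabla b(x)|\le|y-x|/\varrho(x)\quad\text{for }y\in B(x,\varrho(x)).
\]
\end{definition}

\begin{lemma}\label{L:err}
Let $b$ be $(k,\eps,\eta)$-adapted to $u$ with $\eps\le1$, and put $o_x(r)=r/\max(r,\varrho(x))$. Then
\[
\int V_u|u||\mathcal R_bu|\lesssim K^2\sqrt{\eta NP},\qquad
\iint o_x(|z|)\frac{|u(x)|^2|u(y)|^2}{|z|^4}\lesssim\sqrt{\eta NP}.
\]
\end{lemma}

\begin{proof}
Let $q=\frac{2d}{d+2}$ and $G=(M|\nabla u|^q)^{1/q}$, so that $\|G\|_2^2\lesssim N$. Fix a Lebesgue point $x$ of $u$ with $0<G(x)<\infty$, and let $a(r)^2$ be the mean of $|u|^2$ on $B(x,r)$. The Sobolev--Poincar\'e inequality and telescoping give
\[
\osc(u;x,r)\lesssim rG,\qquad |u(x)|+a(r)\lesssim a(r')+r'G\quad(r\le r').
\]
By the definition of $\varrho$,
\[
a(r)\lesssim\bar a(r):=\sqrt\eta\,\max(r,\varrho(x))\,r^{-d/2},\qquad o_x(r)\bar a(r)=\sqrt\eta\,r^{1-d/2}.
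\]
Define $r_0$ by $r_0G=\bar a(r_0)$. Then $|u(x)|\lesssim r_0G$ and $a(r)\lesssim\bar a(\max(r,r_0))$. Splitting each integral at $r_0$ and using $d\ge5$, we obtain
\begin{gather*}
V_u(x)\approx\int_0^\infty a^2r^{d-4}\frac{dr}r\lesssim\frac{\eta}{r_0^2\,o_x(r_0)^2},\qquad
\int_0^\infty o_x^2a^2r^{d-4}\frac{dr}r\lesssim\frac\eta{r_0^2},\\
\int_0^\infty o_x(r)\osc(u;x,2r)\frac{dr}r\lesssim o_x(r_0)\,r_0G .
\end{gather*}
The supremum in \eqref{Rbound} is $\lesssim Ko_x(r)$. Therefore $\sqrt{V_u}\,|\mathcal R_bu|\lesssim K^2\sqrt\eta\,G$ at $x$. Also, by Cauchy--Schwarz in $r$,
\[
|u(x)|^2\int o_x(|z|)\frac{|u(y)|^2}{|z|^4}\,dy\lesssim|u(x)|\,r_0G\,\sqrt{V_u}\,\frac{\sqrt\eta}{r_0}=\sqrt\eta\,G\sqrt{V_u}\,|u(x)| .
\]
Both claims follow by integration, since $\|\sqrt{V_u}\,u\|_2^2=P$.
\end{proof}

Let $\mathsf a(x)$ be a symmetric matrix with $\mathsf a(x)^2\in\D_k$. Define
\begin{equation}\label{G}
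\begin{aligned}
\mathcal G(\mathsf a,u)={}&\iint\frac{k-\tr(\mathsf a(x)\mathsf a(y))}{4|z|^4}|u(x)|^2|u(y)|^2\\
&+\sum_{j=1}^d\iint\mathsf a(x)e_j\cdot\Big(\frac I{4|z|^4}-\frac{z\otimes z}{|z|^6}\Big)\mathsf a(y)e_j\,|u(x)|^2|u(y)|^2 .
\end{aligned}
\end{equation}
The first integrand is nonnegative. The matrix kernel in the second line is $-\frac18\nabla^2|z|^{-2}$, whose Fourier transform is a positive multiple of $|\xi|^{2-d}\xi\otimes\xi$. So the second line is a bounded nonnegative quadratic form of $\mathsf a|u|^2\in L^{\frac d{d-2}}$, and $\mathcal G\ge0$.

\begin{proposition}\label{P:upper}
Let $b$ be $(k,\eps,\eta)$-adapted to $u$, with $\eps,\eta\le1$. Let $\mathsf a(x)$ be the square root of the point of $\D_k$ nearest to $I-\nabla b(x)$. Then $\mathcal S_b(u)\ge-\eps N$, and
\[
F_b(u)\le N-\Big(1-\frac k4\Big)P-\mathcal S_b(u)-\mathcal G(\mathsf a,u)+\mathcal B_b(u)+C(\eps+K^2\eta^{1/4})(N+P).
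\]
\end{proposition}

\begin{proof}
The bound on $\mathcal S_b$ follows from the convexity of $\D_d$. The nearest point map is Lipschitz, and the square root is $\frac12$-H\"older continuous. Hence
\[
(b(x)-b(y))\cdot z=|z|^2-\mathsf a(x)z\cdot\mathsf a(y)z+O\big((\eps+o_x(|z|)^{1/2})|z|^2\big).
\]
This comes from Definition \ref{D:ad} if $|z|<\varrho(x)$, and is trivial otherwise. The first two terms contribute $-(1-\frac k4)P-\mathcal G$ to $F_b$. The remaining ones are estimated by Cauchy--Schwarz and Lemma \ref{L:err}.
\end{proof}

\section{Construction of the weights}\label{S:wei}

\subsection{A convex weight for a family of balls}

\begin{lemma}\label{L:convex}
Let $k\in\{1,2\}$, $m=k+1$ and $0<\eps\le1$. Given finitely many balls $B(x_i,r_i)$, put $\ell^m=\sum r_i^m$. There is a smooth field $b$ with
\[
|b|\lesssim\ell/\eps,\qquad I-\nabla b\in\D_d\ \text{ on }\R^d,\qquad \dist(I-\nabla b,\D_k)\lesssim\eps\ \text{ on }\textstyle\bigcup B(x_i,r_i).
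\]
\end{lemma}

\begin{proof}
{\bf Step 1: Prescribed centers.} Let $z=(z_i)$ be a family of points, $\pi:\R^d\to\R^m$ a coordinate projection, and $S=\bigcup B(\pi z_i,3r_i)$. By the theorems of Brenier and McCann \cite{Br,Mc}, there is a convex function $g$ on $\R^m$ whose gradient transports Lebesgue measure on $S$ to Lebesgue measure on a centered ball, and whose Alexandrov Hessian has determinant $1$ a.e.\ on $S$. The radius of that ball is $\lesssim\ell$, and we may take $|\nabla g|\lesssim\ell$ everywhere. Also $\Delta g\ge1$ on $S$ in the sense of distributions. After mollification, $g$ is smooth and $\Delta g\ge1$ on $\bigcup B(\pi z_i,2r_i)$.

The same $g$ works on $\bigcup B(\pi z_i',r_i)$ for all $z'$ near $z$, and the required properties are preserved by convex combinations. Using a partition of unity on $\mathcal Z=\prod\overline B(x_i,C\ell/\eps)$, we get smooth convex functions $g_\pi^z$, depending continuously on $z\in\mathcal Z$, with
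\[
|\nabla g^z_\pi|\lesssim\ell,\qquad \Delta g^z_\pi\ge1\ \text{ on }\textstyle\bigcup B(\pi z_i,r_i).
\]
Put $g^z=\eps^{-1}\sum_\pi g^z_\pi\circ\pi$. Suppose that at a point of $\bigcup B(z_i,r_i)$ we have $\nabla^2g^z\le\lambda$ on some $m$-dimensional subspace. By the Cauchy--Binet formula, some $\pi$ maps this subspace onto $\R^m$ with an inverse of norm $\lesssim1$. Then $1\le\Delta g_\pi^z\lesssim\eps\lambda$. So all but $k$ eigenvalues of $\nabla^2g^z$ are $\gtrsim1/\eps$ on $\bigcup B(z_i,r_i)$.

\step{Step 2: A fixed point.} The map $Z^z=(\mathrm{id}+\nabla g^z)^{-1}$ is smooth and $1$-Lipschitz. It depends continuously on $z$, and $|Z^z(x)-x|\le C\ell/\eps$ if $C$ was chosen large. By Brouwer's theorem there is $z\in\mathcal Z$ with $z_i=Z^z(x_i)$ for all $i$. Then $Z^z$ maps $B(x_i,r_i)$ into $B(z_i,r_i)$. The field $b=\mathrm{id}-Z^z$ has the stated properties, because $I-\nabla b=(I+\nabla^2g^z\circ Z^z)^{-1}$.
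\end{proof}

\subsection{Weights on a time interval}
Let $u$ be a solution on $[0,T]$. Let $\Lambda_0$ be the tent function of the balls which are $\eta_0$-heavy for $u(t)$ for some $t\in[0,T]$. If $B(x,r)$ is $\eta$-heavy for some $u(t)$ and $\eta\ge\eta_0$, then $B(x,r\sqrt{\eta/\eta_0})$ is $\eta_0$-heavy, so
\begin{equation}\label{deep}
\Lambda_0(x)\ge r\sqrt{\eta/\eta_0}.
\end{equation}
Put
\[
L_1(T)=\int_0^T\delta(u(t))\,dt,\qquad L_2(T)=\int_0^T\sqrt{N(u(t))}\,dt .
\]

\begin{proposition}\label{P:weights}
Let $\eps,\eta_0>0$ be small and $k\in\{1,2\}$. If $k=1$, assume that $E(u)\le E(W)$ and $N(u)>N_W$. There are $b\in C^1_c$ and $\Lambda\ge\Lambda_0$ with the following properties, where $\Lambda^*=(M\Lambda^2)^{1/2}$.
\begin{enumerate}
\item[\rm(a)] $|b|\lesssim\eps\Lambda$ and $\dist(I-\nabla b,\D_d)\lesssim\eps$ on $\R^d$.
\item[\rm(b)] $\dist(I-\nabla b,\D_k)\lesssim\eps$ and $|\nabla^2b|\lesssim(\eps\Lambda_0)^{-1}$ on $\{\Lambda_0>0\}$.
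\item[\rm(c)] $\|\Lambda^*f\|_2\le C_0(1+L_k(T))\|\nabla f\|_2$ for all $f\in\dot H^1$.
\item[\rm(d)] $\|\Lambda^*u(t)\|_2\lesssim C_1+L_k(T)$ for $0\le t\le T$.
\end{enumerate}
The constants $C_0,C_1$ depend only on $u(0),\eps,\eta_0$. Moreover, $C_0$ is uniform for $u(0)$ in a neighborhood of $W$ which depends on $\eta_0$.
\end{proposition}

The implicit constant in (d) does not depend on $\eps$ or $\eta_0$. This will be essential.

\begin{proof}
In this proof, heavy means $\eta_0$-heavy at some time in $[0,T]$. Put $m=k+1$.

\step{Step 1: Covering the heavy balls.} For each center keep the largest heavy ball. By (H) and Vitali's lemma, we can select among these finitely many $B_i=B(x_i,\varrho_i)$ such that the $AB_i$ are disjoint and every heavy ball lies in some $B(x_i,r_i)$, where $r_i=5A\varrho_i$. The constant $A=A(d)\ge2$ is fixed below.

Let $\zeta_i$ be a cutoff equal to $1$ on $B_i$ and supported in $2B_i$, and let $m_i(t)=\|\zeta_iu(t)\|_2^2$. Call $i$ \emph{old} if $m_i(0)>\eta_0\varrho_i^2/2$. Then $2B_i$ is $\eta_0/8$-heavy for $u(0)$. By (H) and disjointness, $\sum_{\rm old}r_i^m$ is bounded in terms of $u(0)$ and $\eta_0$, uniformly for $u(0)$ near $W$.

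If $i$ is not old, there is a time interval $I_i$ on which $m_i$ passes from $\eta_0\varrho_i^2/2$ to $\eta_0\varrho_i^2$ and stays between these values. By \eqref{flux},
\begin{equation}\label{cost}
\eta_0\varrho_i^3\lesssim\int_0^T\!\!\int_{2B_i}|\mathbf p|,\qquad
\sqrt{\eta_0}\,\varrho_i^2\lesssim\int_{I_i}\|\vel\|_{L^2(2B_i)}\,dt .
\end{equation}
The ball $AB_i$ is not heavy. So the mean $c_i$ of $u(t)$ on $AB_i$ satisfies $|c_i|^2|2B_i|\le2^dA^{2-d}\eta_0\varrho_i^2$, which is at most $\eta_0\varrho_i^2/8$ for large $A$. Poincar\'e's inequality then gives $\int_{AB_i}|\nabla u(t)|^2\gtrsim\eta_0$ for $t\in I_i$. Thus each $t$ belongs to $\lesssim N(u(t))/\eta_0$ of the intervals $I_i$. When $k=1$, we deduce from \eqref{cost}, Cauchy--Schwarz and \eqref{vdelta} that
\begin{equation}\label{two}
\sum_{i\text{ not old}}r_i^2\lesssim\eta_0^{-1}\int_0^T\|\vel\|_2\sqrt N\,dt\le\eta_0^{-1}L_1(T).
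\end{equation}

\step{Step 2: The field.} Let $\nu=\sum r_i^m\delta_{x_i}$. Let $\Lambda$ be the tent function of the family $\mathcal F$ of balls $B(y,R)$ with $\nu(\overline B(y,R))\ge(\eps^2R)^m$. The members of $\mathcal F$ lie in a bounded set, and for each center there is a largest one. We have $\Lambda\ge\Lambda_0$, $\Lambda(x_i)\ge\eps^{-2}r_i$, and
\[
\nu\big(\overline B(x,2\Lambda(x))\big)<(2\eps^2\Lambda(x))^m\qquad\text{if }\Lambda(x)>0 .
\]
Take a Whitney partition for $\Lambda$ with $\tau=1$. The balls $B(x_i,r_i)$ which meet $Q$ have their centers in $B(x_Q,\Lambda(x_Q))$. Lemma \ref{L:convex}, applied to these balls, gives a field $b_Q$ with $|b_Q|\lesssim\eps R_Q$. We take $b_Q=0$ if there are no such balls.

The field $\tilde b=\sum\chi_Qb_Q$ belongs to $C_c^\infty$, and $\nabla\tilde b=\sum\chi_Q\nabla b_Q+O(\eps)$. Since $\D_d$ and $\D_k$ are convex, $\tilde b$ satisfies (a) and the first part of (b). Now take a Whitney partition $(\chi_Q)$ for $\Lambda_0$ with $\tau=1$, and set
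\[
b=\tilde b+\sum\chi_Q\big(\omega_{\eps R_Q}*\tilde b-\tilde b\big).
\]
This field is $C^1$ because $\tilde b$ is smooth and $\omega$ is even. On $\{\Lambda_0>0\}$ we have $\nabla b=\sum\chi_Q\,\omega_{\eps R_Q}*\nabla\tilde b+O(\eps)$ and $|\nabla^2b|\lesssim(\eps\Lambda_0)^{-1}$. This proves (a) and (b).

\step{Step 3: The size of $\Lambda$.} Among the largest members of $\mathcal F$ for each center, select balls $B'_l=B(y_l,R_l)$ such that the $2B_l'$ are disjoint and $\Lambda\le\max_l10R_l\mathbf 1_{10B'_l}$. We claim that
\begin{equation}\label{Xi}
\Xi:=\Big(\sum R_l^4\Big)^{1/2}\le C_0(1+L_k(T)).
\end{equation}
For $k=1$ this follows from $\Xi\le\sum R_l^2\le\eps^{-4}\sum r_i^2$ and Step 1.

Let $k=2$. By maximality, $\nu(\overline{B'_l})=(\eps^2R_l)^3$. So $x_i\in\overline{B_l'}$ implies $B(x_i,r_i)\subset2B'_l$. The ball $2B'_l$ is not heavy: otherwise it would lie in some $B(x_i,r_i)$, and $B(y_l,r_i)\in\mathcal F$ would contradict maximality. By \eqref{cost} and Cauchy--Schwarz,
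\[
(\eps^2R_l)^3\lesssim\sum_{\text{old},\ x_i\in\overline{B'_l}}r_i^3+\eta_0^{-1/2}R_l\int_0^T\|\nabla u\|_{L^2(2B'_l)}\,dt .
\]
The indices $l$ for which the first term dominates have bounded $\sum R_l^3$, and hence bounded $\sum R_l^4$. For the others, $R_l^2\le C(\eps,\eta_0)\int_0^T\|\nabla u\|_{L^2(2B'_l)}dt$. Minkowski's inequality now gives \eqref{Xi}.

\step{Step 4: Proof of (c) and (d).} Since $M\mathbf 1_{10B'_l}\lesssim(1+|x-y_l|/R_l)^{-d}$,
\[
\int R_l^2\,M\mathbf 1_{10B_l'}\,|f|^2\lesssim R_l^4\sup_{r\ge R_l}r^{-2}\int_{B(y_l,r)}|f|^2 .
\]
Summing over $l$ gives (c), after enlarging $C_0$. Take $f=u(0)$ and $\gamma=C_0^{-2}$. If the supremum is at least $\gamma$, then $10B'_l$ lies in a bounded set that depends only on $u(0)$ and $\gamma$, by (H). The corresponding part of $\Lambda$ is bounded by a multiple of the indicator function of a fixed ball. Hence $\|\Lambda^*u(0)\|_2\lesssim C_1+\sqrt\gamma\,\Xi\lesssim C_1+L_k(T)$.

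Finally, $\Lambda^*$ is $1$-Lipschitz by Minkowski's inequality. So (d) follows from \eqref{flux} and the bound $\int_0^T\|\vel\|_2\,dt\lesssim L_k(T)$, which for $k=1$ is a consequence of \eqref{vdelta}.
\end{proof}

\section{Exclusion of growth at infinity}\label{S:grow}

For $k=2$, the main term in Proposition \ref{P:upper} is $N-\frac12P=2E$, which cannot absorb errors proportional to $N$. We shall lower $k$ slightly by a time-dependent correction.

\subsection{A variational problem in the plane}
Fix $\ell>0$. Let $\mathcal C$ be the set of convex functions on $\R^2$ with $|\nabla\phi|\le\ell$ and $\Delta\phi\le1$. They satisfy $0\le\nabla^2\phi\le I$. For a bounded, compactly supported density $\sigma\ge0$ of mass $\pi\ell^2$, put
\[
J_\sigma(\phi)=\int\phi\,\sigma+\int_{|y|<\ell}\phi^*(y)\,dy,
\]
where $\phi^*$ is the Legendre transform. This functional is unchanged when a constant is added to $\phi$. It is finite for some $\phi\in\mathcal C$, for example the one with $\phi^*=|y|^2$ on $|y|\le\ell$. By the Arzel\`a--Ascoli theorem and Fatou's lemma, it has a minimizer in $\mathcal C$.

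\begin{lemma}\label{L:plane}
There is an absolute constant $C_*\ge\pi$ with the following properties.
\begin{enumerate}
\item[\rm(a)] If $\phi$ minimizes $J_\sigma$ and a disc $B$ of radius $r$ satisfies $\sigma(B)\ge C_*r^2$, then $\Delta\phi=1$ in $4B$.
\item[\rm(b)] If $\phi_i$ minimizes $J_{\sigma_i}$ for $i=1,2$, and $h=\phi_1-\phi_2$, then
\[
\int|\nabla h|^2(\sigma_1+\sigma_2)\le4\int h\,(\sigma_2-\sigma_1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For continuous $f$, the inequality $\Delta f\le1$ means that the mean of $f$ on each circle of radius $r$ exceeds the value at its center by at most $r^2/4$. Translate all the points in an infimum by the same vector. This shows that the property passes from $f$ to its convex envelope, and from $\phi_1,\phi_2$ to
\[
\bar\phi(x)=\inf_{\xi}\tfrac12\big(\phi_1(x+\xi)+\phi_2(x-\xi)\big).
\]

(a) Let $w\ge0$ solve $-\Delta w=1-\Delta\phi$ in $4B$ with zero boundary values, and extend it by zero. For $0<s\le1$ we have $\Delta(\phi-sw)\le1$ on $\R^2$. Thus the convex envelope $\phi_s$ of $\phi-sw$ belongs to $\mathcal C$, and $\phi_s^*=(\phi-sw)^*$. As in \cite{Ga}, the quotient $(\phi_s^*-\phi^*)/s$ is bounded. It tends to $w(\nabla\phi^*(y))$ wherever $\phi^*$ is differentiable, because $x\cdot y-\phi(x)$ then has a unique maximizer. Minimality and the area formula give
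\[
\int w\,\sigma\le\int_{|y|<\ell}w(\nabla\phi^*(y))\,dy\le\int w\det\nabla^2\phi\le\int w .
\]
The Green function of $4B$ is $\gtrsim\dist(y,\partial(4B))/r$ for $x\in B$, and its integral in $x$ is $\lesssim r\dist(y,\partial(4B))$. Hence $\inf_Bw\gtrsim r^{-2}\int w$. For large $C_*$ this forces $w=0$.

(b) We have $\bar\phi\in\mathcal C$ and $\bar\phi^*=\frac12(\phi_1^*+\phi_2^*)$. Take $\xi=-\frac12\nabla h(x)$ and use $\nabla^2\phi_i\le I$. This gives $\bar\phi\le\frac12(\phi_1+\phi_2)-\frac18|\nabla h|^2$. Now add the two inequalities $J_{\sigma_i}(\phi_i)\le J_{\sigma_i}(\bar\phi)$.
\end{proof}

\subsection{A time-dependent weight}

\begin{lemma}\label{L:dyn}
Let $\ell,\eta>0$ be small, $Q$ a ball of radius $R$, and $\Pi$ the orthogonal projection onto a plane. Let $u$ be a solution on $[0,T]$ with $\int_{4Q}|u(t)|^2\le\ell^2\eta R^2/(4C_*)$ for all $t$. There is a smooth field $b_Q(t,\cdot)$ on $2Q$, with values in the range of $\Pi$ and Lipschitz in $t$ into $C^1(2Q)$, such that:
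\begin{enumerate}
\item[\rm(a)] $|b_Q|\le\ell R$, and $\nabla b_Q$ is symmetric with $0\le\nabla b_Q\le\Pi$;
\item[\rm(b)] if $B(x,r)\subset2Q$ is $\eta$-heavy for $u(t)$, then $\dv b_Q(t)=1$ and $|\nabla^2b_Q(t)|\lesssim1/r$ on $B(x,r)$;
\item[\rm(c)] for a.e.\ $t$ and all $K\ge1$, the function $w_Q=\mathbf 1_Q|\partial_tb_Q|$ satisfies
\[
\iint_{Kr\le R}(\omega_{Kr}*w_Q)^2|u_r|^2\dm+\eta R^{2-d}\int w_Q^2\lesssim\ell^{-4}\int_{4Q}|\nabla u|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, $Q$ is the unit ball. We identify the plane with $\R^2$.

\step{Step 1: Definition.} Let $\zeta$ be a cutoff equal to $1$ on $3Q$ and supported in $4Q$. Choose $s<1$ smaller than the radius of every $\eta$-heavy ball on $[0,T]$, and let $\omega'_s$ be a planar mollifier at scale $s$. With $\kappa=4C_*/\eta$ and $\mathbb D=\{|x'|<10\}\subset\R^2$, put
\[
\sigma_t=\kappa\,\omega'_s*\Pi_\#(\zeta^2|u(t)|^2)+c(t)\mathbf 1_{\mathbb D}.
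\]
Here $\Pi_\#$ denotes the marginal, and $c(t)$ is chosen so that the total mass is $\pi\ell^2$. Then $\ell^2/200\le c(t)\le\ell^2/100$, and $t\mapsto\sigma_t$ is continuous into $L^\infty$. Let $\phi_t$ minimize $J_{\sigma_t}$, and set
\[
b_Q(t,x)=(\omega'_s*\nabla\phi_t)(\Pi x).
\]
Then (a) holds. In case (b), $\sigma_t(B(\Pi x,2r))\ge\kappa\eta r^2=C_*(2r)^2$. So $\Delta\phi_t=1$ in $B(\Pi x,8r)$, where $\nabla^2\phi_t$ is therefore harmonic and bounded. This gives (b).

\step{Step 2: A maximal inequality.} Call a disc $B$ of radius $r$ \emph{saturated} at time $t$ if $\sigma_t(B)\ge2C_*r^2$. Such a disc has $r\le\ell$ and meets $\{|x'|\le5\}$, so $4B\subset\mathbb D$. Suppose that $f\in L^2(\mathbb D)$, extended by zero, is harmonic in $4B$ for each saturated $B$. We claim that
\begin{equation}\label{carl}
\int(Mf)^2\sigma_t\lesssim\|f\|_{L^2(\mathbb D)}^2 .
\end{equation}
Let the mean of $|f|$ on $B(x',r)$ exceed $\lambda$. Let $r'$ be the largest radius $\ge r$ of a saturated disc centered at $x'$, or $r'=r$ if there is none. By harmonicity, the mean of $|f|$ on $B(x',2r')$ is $\gtrsim\lambda$. By the choice of $r'$, we have $\sigma_t(B(x',10r'))\lesssim r'^2$. Vitali's lemma gives $\sigma_t\{Mf>\lambda\}\lesssim|\{Mf>c\lambda\}|$, and \eqref{carl} follows.

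\step{Step 3: Dependence on time.} Put $N_Q=\int_{4Q}|\nabla u|^2$. By \eqref{flux} and Cauchy--Schwarz, every Lipschitz function $h$ with mean zero on $\mathbb D$ satisfies
\[
\Big|\frac d{dt}\int h\,\sigma_t\Big|\lesssim\sqrt{\kappa N_Q}\,\Big(\int(|\nabla h|^2+h^2)\sigma_t\Big)^{1/2}.
\]
Take $t_1<t_2$ so close that $\sigma_t\le2\sigma_{t_i}$ for $t\in[t_1,t_2]$ and $i=1,2$. Let $h$ be $\phi_{t_1}-\phi_{t_2}$ minus its mean on $\mathbb D$. By Lemma \ref{L:plane}(a), $h$ is harmonic in $4B$ whenever $B$ is saturated at a time in $[t_1,t_2]$. So \eqref{carl} applies to $h$ and to $\nabla h$. With Poincar\'e's inequality on $\mathbb D$ and Lemma \ref{L:plane}(b), we get
\[
\ell^2\|\nabla h\|_{L^2(\mathbb D)}^2\lesssim\|\nabla h\|_{L^2(\mathbb D)}\int_{t_1}^{t_2}\sqrt{\kappa N_Q}\,dt .
\]
Thus $t\mapsto\nabla\phi_t$ is Lipschitz into $L^2(\mathbb D)$. For a.e.\ $t$, its derivative $f$ satisfies $\|f\|_2^2\lesssim\ell^{-4}\kappa N_Q$ and the hypothesis of Step 2. This bounds the second term in (c).

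For the first term, apply Lemma \ref{L:LP} to $\Theta=(\omega_{Kr}*w_Q)^2\mathbf 1_{Kr\le1}$. The function $\Theta^*$ is supported in $3Q$, and $\Theta^*(x)\lesssim Mf(x')^2$ whenever $|x'-\Pi x|\le s$. Hence
\[
\kappa\int\Theta^*|u|^2\lesssim\int(Mf)^2\sigma_t\lesssim\ell^{-4}\kappa N_Q .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T:nogrow}}
We shall choose small constants $\ell,\beta,1/K,\eta$, in this order and depending only on $d$, and take $C_d=32d/\beta$. After that we choose $\eps$, and finally $\eta_0$.

Suppose that the theorem fails. If $E\le0$, then $N\ge2N_W$ by \eqref{sharp}. So in all cases, after a time translation,
\[
N(u(t))\ge\max(C_dE,c_*)\quad\text{for }t\ge0,\qquad\text{where }c_*>0 .
\]
In particular $P=2N-4E\ge N$. Fix $T>0$, and let $b^0$ be the field of Proposition \ref{P:weights} with $k=2$.

\step{Step 1: The corrected weight.} Take a Whitney partition for $\Lambda_0$ with $\tau=\eps^2$. Keep only those $Q$ which meet a ball that is $\eta$-heavy at some time in $[0,T]$. By (H) and \eqref{deep}, there are finitely many of them.

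A ball $B(y,r)$ with $r>\Lambda_0(y)$ is never $\eta_0$-heavy, and $\Lambda_0\approx\eps^{-2}R_Q$ on $10Q$. Hence, for $\eta_0=c\eps^6\eta$,
\begin{equation}\label{light}
\int_{B(y,r)}|u(t)|^2\le\eps^2\eta\,r^2\qquad(y\in4Q,\ r\ge R_Q,\ 0\le t\le T).
\end{equation}
By \eqref{deep}, an $\eta$-heavy ball which meets $Q$ has radius $\lesssim\eps R_Q$. By Proposition \ref{P:weights}(b), there is $D_Q\in\D_2$ with $I-\nabla b^0=D_Q+O(\eps)$ on $4Q$.

Let $\mu_Q$ be the second largest eigenvalue of $D_Q$. Let $\Pi_Q$ project onto a plane spanned by eigenvectors for the two largest eigenvalues, so that $\mu_Q\Pi_Q\le D_Q$. For $\eps\ll\ell$, Lemma \ref{L:dyn} applies to $Q$ and $\Pi_Q$. Put
\[
b(t)=b^0+\beta\sum_Q\mu_Q\chi_Qb_Q(t),\qquad \eps_1=C(\eps+\beta\ell).
\]
Then $|b|\lesssim\eps\Lambda$, and
\begin{equation}\label{Dtot}
I-\nabla b=\Big(1-\sum\chi_Q\Big)(I-\nabla b^0)+\sum\chi_Q\big(D_Q-\beta\mu_Q\nabla b_Q\big)+O(\eps_1).
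\end{equation}
The matrix $D_Q-\beta\mu_Q\nabla b_Q$ lies between $(1-\beta)D_Q$ and $D_Q$. On a ball of radius $r$ that is $\eta$-heavy at time $t$, we have $\sum\chi_Q=1$, and the trace of this matrix is
\[
\tr D_Q-\beta\mu_Q\le2-\beta/d .
\]
Indeed, either $\mu_Q\ge1/d$, or $\tr D_Q\le1+(d-1)/d$. On the same ball, $|\nabla^2b|\lesssim(\eps+\beta)/r$. Therefore $b(t)$ is $(2-\beta/d,\eps_1,\eta)$-adapted to $u(t)$. By Proposition \ref{P:upper} and \eqref{Bbound},
\begin{equation}\label{F2}
F_b(u)\le2E-\frac\beta{4d}P-\mathcal S_b(u)+C\big(\eps_1+K^{-1}+K^2\eta^{1/4}\big)P .
\end{equation}

\step{Step 2: The time derivative of the weight.} We have $\frac d{dt}\A_b(u)=2F_b(u)+\A_{\partial_tb}(u)$ for a.e.\ $t$. In the last term, split the sum over $Q$ according to whether $Kr\le R_Q$ or not.

If $Kr\le R_Q$, the contribution of $Q$ is supported in $2Q$ and involves only $\Pi_Q\nabla u_r$. On $2Q$, \eqref{Dtot} gives
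\[
\mu_Q^2|\Pi_Q\nabla u_r|^2\le2\Re(I-\nabla b^r)\nabla u_r\cdot\nabla\bar u_r+C\eps_1|\nabla u_r|^2,
\]
and the right side is nonnegative on all of $\R^d$. By Lemma \ref{L:dyn}(c), Cauchy--Schwarz and bounded overlap, these terms contribute at most
\[
C\beta\ell^{-2}\sqrt N\,\big(\mathcal S_b+C\eps_1N\big)^{1/2}\le\mathcal S_b+C(\eps_1+\beta^2\ell^{-4})N .
\]
If $Kr>R_Q$ and $y\in Q$, then \eqref{light} gives $(\omega_{Kr}*|u_r|^2)(y)\lesssim\eps^2\eta(Kr)^{2-d}$. By Jensen's inequality and Lemma \ref{L:dyn}(c), these terms contribute at most
\[
C\sqrt N\Big(\sum_Q\eps^2\eta R_Q^{2-d}\int w_Q^2\Big)^{1/2}\lesssim\eps\ell^{-2}N .
\]
Adding \eqref{F2}, and recalling that $\mathcal S_b\ge-\eps_1N$, we obtain
\[
\frac12\frac d{dt}\A_b(u)\le2E-\frac\beta{4d}P+C\big(\beta\ell+\beta^2\ell^{-4}+K^{-1}+K^2\eta^{1/4}+\eps\ell^{-2}\big)P .
\]
Choose the constants in the stated order, so that the last term is at most $\frac\beta{8d}P$. Since $P\ge N\ge C_dE$, it follows that
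\[
\frac d{dt}\A_b(u)\le-\frac\beta{8d}N .
\]

\step{Step 3: Conclusion.} Write $L=L_2$, so that $L'^2=N$ and $L\to\infty$. By \eqref{Abound} and Proposition \ref{P:weights}(d),
\[
Y(T):=\int_0^TL'^2\,dt\lesssim\beta^{-1}\eps\,\big(C_1+L(T)\big)\big(L'(0)+L'(T)\big)\qquad\text{for all }T>0 .
\]
Recall that $L'\ge\sqrt{c_*}$. Fix $\eps$ small in terms of $\beta$ and $L'(0)/\sqrt{c_*}$. Then $Y\le\frac14LL'$ for all large $T$. Consequently $Y'=L'^2\ge4YL'/L$, so $Y\ge cL^4$, and then $L'\ge4Y/L\ge cL^3$. Thus $L$ becomes infinite in finite time, which is absurd. \qed

\section{Modulation}\label{S:mod}

\begin{lemma}\label{L:mod}
There is $\delta_0>0$ such that, if $E(u)\le E(W)$ and $\delta(u)\le\delta_0$, then
\[
e^{i\theta}\lambda^{\frac{d-2}2}u(\lambda x+y)=W+h,\qquad h\perp\mathcal N,\qquad \|h\|_{\dot H^1}\approx|\alpha|\approx\delta(u),
\]
where $\alpha=(h,W)_{\dot H^1}/N_W$. Along a solution, the parameters are $C^1$ and
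\begin{equation}\label{modder}
|\alpha'|+|\theta'|+|\lambda'|/\lambda+|y'|/\lambda\lesssim\delta/\lambda^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $\delta(u_n)\to0$, then $P(u_n)\to N_W$. By \eqref{big} and \eqref{sharp}, a subsequence converges strongly to a ground state, up to symmetries. The implicit function theorem now gives the parameters, with $h$ small. Since
\[
0\ge E(u)-E(W)=\alpha^2\Phi(W)+\Phi(h-\alpha W)+O(\|h\|_{\dot H^1}^3),
\]
Lemma \ref{L:coer} yields $\|h\|_{\dot H^1}\approx|\alpha|$. Also $N(u)-N_W=2\alpha N_W+N(h)$, so $\delta\approx|\alpha|$.

For \eqref{modder}, pair the equation of $h$ with $\Delta W$, $i\Delta W$, $\Delta\widetilde W$ and $\Delta\partial_jW$, as in \cite[Section 4]{MWX}. The left side $\Sigma$ of \eqref{modder} then satisfies $\Sigma\lesssim\delta/\lambda^2+\delta\Sigma$.
\end{proof}

\begin{lemma}\label{L:lin}
Fix $K$. Let $b_n\in C^1_c$ have uniformly bounded gradients which converge locally uniformly to a constant symmetric matrix $H$. If $h_n\to0$ in $\dot H^1$, then
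\[
F_{b_n}(W+h_n)=F_H(W+h_n)+o(\|h_n\|_{\dot H^1}).
\]
\end{lemma}

\begin{proof}
Both functionals vanish at $W$, and their second derivatives are uniformly bounded near $W$. Let $\bar b_n=b_n(0)+Hx$. Since $E'(W)=0$, their differentials at $W$ are $E''(W)(\cdot,A_{b_n}W)$ and $E''(W)(\cdot,A_{\bar b_n}W)$. So it suffices to show that $A_{e_n}W\to0$ in $\dot H^1$, where $e_n=b_n-\bar b_n$. By duality,
\[
\|A_{e_n}W\|_{\dot H^1}^2\lesssim\iint r^{-2}|X_{e_n^r}W_r|^2\dm .
\]
The integrand tends to zero pointwise. It is dominated by a multiple of $r^{-2}\big((|x|+Kr)|\nabla W_r|+|W_r|\big)^2$, which is integrable because $W$ and $x_i\partial_jW$ lie in $\dot H^1$.
\end{proof}

\begin{lemma}\label{L:trap}
After decreasing $\delta_0$, the following holds. Let $u$ be a solution with $E(u)=E(W)$ and $\delta\le\delta_0$ on $[t_1,t_2]$, and let $(\lambda,y)=(1,0)$ at one of the endpoints. Then, on $[t_1,t_2]$,
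\[
|\lambda-1|+|y|\le\tfrac12,\qquad \delta(t)\lesssim\delta_0\big(e^{-c(t-t_1)}+e^{-c(t_2-t)}\big).
\]
\end{lemma}

\begin{proof}
Take $K=1$ and $b=x\chi(x/R)$, with a cutoff $\chi$ equal to $1$ near $0$. Note that $F_I=N-P=N_W-N$. By Lemma \ref{L:lin}, we can fix $R$, and then any small $\delta_0$, so that $|F_b(u)-F_I(u)|\le\delta/2$ whenever $|\lambda-1|+|y|\le\frac12$.

The functional $\A_b$ vanishes on ground states, so \eqref{Abound} gives $|\A_b(u)|\le C_R\delta$. As long as $|\lambda-1|+|y|\le\frac12$, Lemma \ref{L:vir} therefore yields
\[
\int_s^t\delta\lesssim\delta(s)+\delta(t).
\]
By \eqref{modder} the parameters move by $O(\delta_0)$, and the first claim follows by continuity.

The function $\Gamma(\tau)=\int_{t_1+\tau}^{t_2-\tau}\delta$ satisfies $\Gamma\lesssim-\Gamma'$. Hence $\Gamma\lesssim\delta_0e^{-c\tau}$. Since $|\alpha'|\lesssim|\alpha|$, the values of $\delta$ on an interval of length one are comparable. This gives the pointwise bound.
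\end{proof}

\begin{corollary}\label{C:trap}
If $E(u)=E(W)$ and $\delta\le\delta_0$ on $[t_1,T_+)$, then $T_+=\infty$ and $u(t)$ converges exponentially in $\dot H^1$ to a ground state.
\end{corollary}

\begin{proof}
The solution stays within $O(\delta_0)$ of a compact set of ground states, so its local existence time is bounded from below. Now let $t_2\to\infty$ in Lemma \ref{L:trap} and integrate \eqref{modder}.
\end{proof}

\section{Convergence to $W$ in the supercritical case}\label{S:sup}

\begin{proposition}\label{P:sup}
Let $u$ be a solution with $E(u)\le E(W)$, $N(u)>N_W$ and $T_+=\infty$. Then $E(u)=E(W)$, and $u(t)$ converges exponentially in $\dot H^1$ to a ground state as $t\to+\infty$.
\end{proposition}

\subsection{The sign of the virial}
We first show that one direction may be omitted from the classical virial.

\begin{lemma}\label{L:const}
There is $c_0>0$ such that, if $E(U)\le E(W)$, $N(U)>N_W$ and $D\in\D_1$, then
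\[
F_{I-D}(U)\le2\big(E(U)-E(W)\big)-c_0\,\delta(U).
\]
\end{lemma}

\begin{proof}
The left side is affine in $D$, so we may take $D=0$ or, after a rotation, $D=e_1\otimes e_1$. In the first case, $F_I=4(E(U)-E(W))-\delta(U)$.

In the second case, write $x=(x_1,x')$ and put $U_s=s^{\frac{d-1}4}U(x_1,\sqrt s\,x')$ and $f(s)=E(U_s)$. Then $F_{I-D}(U)=2f'(1)$ and
\begin{gather*}
N(U_s)=\|\partial_1U\|_2^2+s\|\nabla'U\|_2^2,\qquad P(U_s)=c\int\big|\widehat{|U|^2}\big|^2g_\xi(s)\,d\xi,\\
g_\xi(s)=s^{\frac{d-1}2}\big(\xi_1^2+s|\xi'|^2\big)^{-\frac{d-4}2}.
\end{gather*}
With $q=\frac{d-4}2$ and $\tau=\xi_1^2/(\xi_1^2+s|\xi'|^2)$, one computes
\[
s^2g_\xi''/g_\xi=\big(\tfrac32+q\tau\big)\big(\tfrac12+q\tau\big)-q\tau(1-\tau)\ge\tfrac34 .
\]
Also $g_\xi(s)\ge s^{\frac{d-1}2}g_\xi(1)$ for $s\le1$, and $P(U)\ge N(U)$. By Taylor's formula,
\[
f(s)\le f(1)-(1-s)f'(1)-c(1-s)^2N(U)\qquad(0\le s\le1),
\]
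where $f(0)=\frac12\|\partial_1U\|_2^2$.

If $\|\partial_1U\|_2^2<N_W$, choose $s\in(0,1)$ with $N(U_s)=N_W$. Otherwise take $s=0$. In both cases $f(s)\ge E(W)$ and $1-s\ge\delta(U)/N(U)$. Dividing by $1-s$, we get $f'(1)\le E(U)-E(W)-c\,\delta(U)$.
\end{proof}

\begin{proposition}\label{P:sign}
There are $K,\eps_*,\eta,c_1>0$, depending only on $d$, such that
\[
F_b(u)\le-c_1\delta(u)
\]
whenever $E(u)\le E(W)$, $N(u)>N_W$, and $b\in C^1_c$ is $(1,\eps_*,\eta)$-adapted to $u$.
\end{proposition}

\begin{proof}
If $N\ge2N_W$, then $P\ge\frac32N$ and $N-\frac34P\le-\frac1{12}P$. The claim then follows from Proposition \ref{P:upper} and \eqref{Bbound}, for large $K$ and small $\eps_*,\eta$.

Now let $N\le2N_W$, and fix a large $K$. Suppose that $b_n$ is $(1,\eps_n,\eta_n)$-adapted to $u_n$, where $\eps_n,\eta_n\to0$, and that $F_{b_n}(u_n)>-\frac18c_0\delta(u_n)$. We pass to subsequences freely. Let $N_*,P_*,E_*,\delta_*$ be the limits of $N,P,E,\delta$ along $u_n$.

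Using the symmetries, we may assume that $u_n\rightharpoonup U\ne0$. If $\delta_*=0$, we arrange that $u_n=W+h_n$ as in Lemma \ref{L:mod}. If $\delta_*>0$, we take for $U$ the profile in \eqref{big}. Since $U\ne0$ and $\eta_n\to0$, the radii $\varrho_n(x)$ tend to infinity locally uniformly. By Definition \ref{D:ad}, $\nabla b_n\to I-D$ locally uniformly, for some constant $D\in\D_1$.

\step{Case 1: $\delta_*=0$.} Lemmas \ref{L:lin} and \ref{L:const} give $F_{b_n}(u_n)\le-(c_0-o(1))\delta(u_n)$, a contradiction.

\step{Case 2: $\delta_*>0$.} We have $P_*\ge2N_*-N_W$. So \eqref{big} gives
\[
N(U)\ge N_W+\delta_*/2,\qquad 0\le P_*-P(U)\le N_*-N(U)\le\delta_* .
\]
In particular $E(U)\le E_*\le E(W)$. By Fatou's lemma and the weak lower semicontinuity of the quadratic form in \eqref{G},
\[
\liminf\mathcal S_{b_n}(u_n)\ge\int D\nabla U\cdot\nabla\overline U,\qquad
\liminf\mathcal G(\mathsf a_n,u_n)\ge\mathcal G(D^{1/2},U).
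\]
The functions $r|\nabla^2b_n^r|$ are $\lesssim1/K$ and tend to zero pointwise. By dominated convergence and Cauchy--Schwarz,
\[
\limsup|\mathcal B_{b_n}(u_n)|=\limsup|\mathcal B_{b_n}(u_n-U)|\lesssim\delta_*/K .
\]
Proposition \ref{P:upper} and Lemma \ref{L:const} now give
\begin{align*}
\limsup F_{b_n}(u_n)&\le F_{I-D}(U)+\big(N_*-N(U)\big)-\tfrac34\big(P_*-P(U)\big)+C\delta_*/K\\
&\le F_{I-D}(U)+2\big(E_*-E(U)\big)+C\delta_*/K\\
&\le-c_0\delta_*/2+C\delta_*/K .
\end{align*}
This is a contradiction once $C/K\le c_0/4$.
\end{proof}

\subsection{Proof of Proposition \ref{P:sup}}
Take $K,\eps_*,\eta$ from Proposition \ref{P:sign}. Let $\eps\le c\eps_*$ and $\eta_0=c\eps^2\eta$. By \eqref{deep}, the field of Proposition \ref{P:weights} with $k=1$ is $(1,\eps_*,\eta)$-adapted to $u(t)$ for all $t\in[0,T]$. Therefore
\begin{equation}\label{mono}
2c_1\int_0^T\delta\,dt\le\A_b(u(0))-\A_b(u(T)).
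\end{equation}

\step{Step 1: Integrability of $\delta$.} By Theorem \ref{T:nogrow}, there are $T_n\to\infty$ and $N_1$ such that $N(u(0))\le N_1$ and $N(u(T_n))\le N_1$. From \eqref{mono}, \eqref{Abound} and Proposition \ref{P:weights}(d),
\[
L_1(T_n)\lesssim\eps\sqrt{N_1}\,\big(C_1+L_1(T_n)\big).
\]
Choosing $\eps$ small in terms of $N_1$, we find that $\int_0^\infty\delta\,dt<\infty$. In particular $\liminf_{t\to\infty}\delta=0$. By \eqref{sharp}, $E(u)\ge E(W)-\delta^2/(4N_W)$. Hence $E(u)=E(W)$.

\step{Step 2: No exit.} Now fix $\eps=c\eps_*$. Choose a time at which $\delta$ is very small. After applying the symmetries, this time is $0$ and $u(0)=W+h$ with $\|h\|_{\dot H^1}\approx\delta(0)$. The constant $C_0$ of Proposition \ref{P:weights} then depends only on $d$.

Since $\A_b$ vanishes on ground states, \eqref{mono}, \eqref{Abound}, Lemma \ref{L:mod} and Proposition \ref{P:weights}(c) give
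\[
L_1(T)\lesssim\big(1+L_1(T)\big)\big(\delta(0)+\delta(T)\big)\qquad\text{whenever }\delta(T)\le\delta_0 .
\]
Let $T\to\infty$ along a sequence with $\delta(T)\to0$. We get $\int_0^\infty\delta\,dt\lesssim\delta(0)$.

Suppose that $\delta$ reaches $\delta_0$, for the first time at $t'$. By Lemma \ref{L:trap}, $\lambda\approx1$ on $[0,t']$. Then \eqref{modder} gives
\[
\delta_0\lesssim|\alpha(t')|\lesssim\delta(0)+\int_0^{t'}\delta\,dt\lesssim\delta(0),
\]
which is false if $\delta(0)$ is small enough. So $\delta<\delta_0$ for all $t\ge0$, and Corollary \ref{C:trap} applies. \qed

\section{Convergence to $W$ in the subcritical case}\label{S:sub}

The next proof uses Proposition \ref{P:uniq} below, which is independent of this section.

\begin{proposition}\label{P:sub}
Let $u$ be a solution with $E(u)=E(W)$ and $N(u)<N_W$. Suppose that $\delta(t_n)\to0$ for some $t_n\to T_+$. Then $T_+=\infty$, and $u(t)$ converges exponentially in $\dot H^1$ to a ground state.
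\end{proposition}

\begin{proof}
If not, Corollary \ref{C:trap} shows that for large $n$ there is a first time $t_n'>t_n$ with $\delta(t'_n)=\delta_0$. Use the symmetries to move $t_n'$ to $0$, with parameters $(\theta,\lambda,y)=(0,1,0)$ at that time. We obtain solutions $u_n$ with $\delta\le\delta_0$ on $[-\tau_n,0]$ and $\delta(u_n(-\tau_n))\to0$.

By Lemma \ref{L:trap} and the bound $|\alpha'|\lesssim|\alpha|$, we have $\tau_n\to\infty$ and
\[
\delta(u_n(t))\lesssim\delta_0\big(e^{ct}+e^{-c(t+\tau_n)}\big).
\]
The $u_n$ stay close to a compact set of ground states. So they are bounded in $l(J)$ for each compact $J\subset(-\infty,0]$. By local compactness, a subsequence converges weakly in $\dot H^1$, for every $t\le0$, to a solution $U$. By \eqref{modder}, the parameters of $u_n$ converge locally uniformly, and their limits have derivatives $O(e^{ct})$. Hence $U(t)$ converges exponentially to a ground state as $t\to-\infty$. In particular $E(U)=E(W)$.

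Put $w_n=u_n(0)-U(0)$. Since $w_n\rightharpoonup0$, we have $E(u_n(0))=E(U(0))+E(w_n)+o(1)$. Thus $E(w_n)\to0$. As $\|w_n\|_{\dot H^1}\lesssim\delta_0$, it follows from \eqref{sharp} that $w_n\to0$ in $\dot H^1$. Therefore $N(U(0))=N_W-\delta_0$.

Apply Proposition \ref{P:uniq} to $\overline U(-t)$, and then Theorem \ref{T:MWX}. We see that $U$ scatters as $t\to+\infty$. By stability, so does $u_n$ for large $n$, and hence so does $u$. Then $P(u(t))\to0$ and $N(u(t))\to N_W/2$, contrary to $\delta(t_n)\to0$.
\end{proof}

\section{Uniqueness and the classification}\label{S:cla}

\subsection{Uniqueness without symmetry}

\begin{proposition}\label{P:uniq}
A solution with $\|u(t)-W\|_{\dot H^1}\le Ce^{-ct}$ for some $c>0$ and all large $t$ is radial. Consequently it is $W$ or a time translate of $W^+$ or $W^-$.
\end{proposition}

\begin{proof}
The function $h=u-W$ solves $\partial_th+\mathcal Lh=R(h)$, where $\mathcal L=iE''(W)$ and $R$ collects the quadratic and cubic terms. We use the Strichartz estimates of \cite[Section 2.5]{MWX}, which do not rely on symmetry. They show that $e^{-t\mathcal L}$ is a group on $\dot H^1$, that $\|h\|_{l([t,\infty))}\le Ce^{-ct}$, and that
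\[
\|\nabla(R(g)-R(g'))\|_{L_t^{3/2}L_x^{6d/(3d+4)}(J)}\lesssim\big(\|g\|_{l(J)}+\|g'\|_{l(J)}\big)\|g-g'\|_{l(J)}
\]
for $|J|\le1$ and small $g,g'$.

\step{Step 1: The linear flow.} Let $X\subset\dot H^1$ consist of the functions with zero mean on every sphere centered at the origin. The group preserves $X$ and $\Phi$. For a linear solution in $X$, write
\[
v=\sum c_j\partial_jW+v^\perp,\qquad v^\perp\perp\partial_jW\quad(1\le j\le d).
\]
Then $v^\perp$ is also orthogonal to $W$, $iW$ and $\widetilde W$. By Lemma \ref{L:coer}, $\|v^\perp(t)\|^2_{\dot H^1}\approx\Phi(v(t))=\Phi(v(0))$. Pairing the equation with $\Delta\partial_jW$ gives $|c_j'|\lesssim\|v^\perp\|_{\dot H^1}$. Hence $\|e^{-t\mathcal L}\|_{X\to X}\lesssim1+|t|$.

\step{Step 2: Radial symmetry.} Let $O$ be a rotation, and let $v=h-h\circ O$. Both $v$ and the source term $R(h)-R(h\circ O)$ have zero spherical means. For large integers $n$, the estimates above give
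\[
v(n+1)=e^{-\mathcal L}v(n)+f_n,\qquad f_n\in X,\qquad \|f_n\|_{\dot H^1}\le Ce^{-cn}\|v(n)\|_{\dot H^1}.
\]
Since $v$ decays exponentially, Step 1 allows us to write $v(n)=-\sum_{m\ge n}e^{(m+1-n)\mathcal L}f_m$. Therefore
\[
\sup_{m\ge n}\|v(m)\|_{\dot H^1}\le Ce^{-cn}\sup_{m\ge n}\|v(m)\|_{\dot H^1},
\]
and $v(n)=0$ for large $n$. By uniqueness $u=u\circ O$. So $u$ is radial, and Proposition \ref{P:rad} applies.
\end{proof}

\subsection{Proof of Theorems \ref{T:main} and \ref{T:below}}
Consider part (a) of Theorem \ref{T:main}. If $\inf_I\delta>0$, then $u$ is global and scatters in both directions by Theorem \ref{T:LMZ}. Otherwise, since $\delta$ is continuous and positive, it tends to zero along a sequence that approaches an endpoint of $I$. After time reversal this endpoint is $T_+$. Propositions \ref{P:sub} and \ref{P:uniq} show that $u=W^-$ up to symmetries, and in particular $I=\R$.

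Part (b) is the case of equality in \eqref{sharp}.

Finally, suppose that $E(u)\le E(W)$, $N(u)>N_W$ and $I$ is unbounded. After time reversal, $T_+=\infty$. Proposition \ref{P:sup} gives $E(u)=E(W)$, which proves Theorem \ref{T:below}. Together with Proposition \ref{P:uniq}, it also gives $u=W^+$ up to symmetries, which proves (c). \qed

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Structure of null sets in the plane and applications}, European Congress of Mathematics, Eur. Math. Soc., 2005, 3--22.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.

\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

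\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. 35 (1982), 771--831.

\bibitem{CWW} S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, \emph{Some weighted norm inequalities concerning the Schr\"odinger operators}, Comment. Math. Helv. 60 (1985), 217--246.

\bibitem{CW} M. Chen and H. Wang, \emph{Dynamics of subcritical threshold solutions for the three-dimensional energy-critical NLS}, arXiv:2611.09185.

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009), 1787--1840.

\bibitem{Ga} W. Gangbo, \emph{An elementary proof of the polar factorization of vector-valued functions}, Arch. Rational Mech. Anal. 128 (1994), 381--399.

\bibitem{Ge} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998), 213--233.

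\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977), 1794--1797.

\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006), 645--675.

\bibitem{LMZ} D. Li, C. Miao and X. Zhang, \emph{The focusing energy-critical Hartree equation}, J. Differential Equations 246 (2009), 1139--1163.

\bibitem{LZ} D. Li and X. Zhang, \emph{Dynamics for the energy critical nonlinear Schr\"odinger equation in high dimensions}, J. Funct. Anal. 256 (2009), 1928--1961.

\bibitem{LLTX1} X. Li, C. Liu, X. Tang and G. Xu, \emph{Nondegeneracy of positive bubble solutions for generalized energy-critical Hartree equations}, arXiv:2304.04139.

\bibitem{LLTX2} X. Li, C. Liu, X. Tang and G. Xu, \emph{Dynamics of radial threshold solutions for generalized energy-critical Hartree equation}, arXiv:2310.14646.

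\bibitem{MMMZ} Z. Ma, C. Miao, J. Murphy and J. Zheng, \emph{Dynamics of subcritical threshold solutions for the 4d energy-critical NLS}, arXiv:2508.02608.

\bibitem{MMYZZ} Z. Ma, C. Miao, K. Yang, X. Zhang and J. Zheng, \emph{Threshold and below-threshold dynamics for the energy-critical NLS: the higher-kinetic-energy regime}, arXiv:2610.22447.

\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.

\bibitem{MWX} C. Miao, Y. Wu and G. Xu, \emph{Dynamics for the focusing, energy-critical nonlinear Hartree equation}, Forum Math. 27 (2015), 373--447; arXiv:1104.1229.

\bibitem{MXZ08} C. Miao, G. Xu and L. Zhao, \emph{The Cauchy problem of the Hartree equation}, J. Partial Differential Equations 21 (2008), 22--44.

\bibitem{MXZ09} C. Miao, G. Xu and L. Zhao, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing Hartree equation in the radial case}, Colloq. Math. 114 (2009), 213--236.

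\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991), 317--330.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Dynamics of subcritical threshold solutions for energy-critical NLS}, arXiv:1811.07239.

\bibitem{Ya} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.

\bibitem{MC} \emph{Finite-time blowup for the focusing mass-critical NLS with negative energy}, preprint, arXiv:2612.38282.

\bibitem{SC} \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, preprint, arXiv:2612.14554.

\end{thebibliography}

\end{document}
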